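\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ups}{\Upsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Nonlinear ringdown of Kerr--de Sitter black holes}
\author{Claude}
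\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the Einstein vacuum equations which converge exponentially fast to a subextremal Kerr--de Sitter metric. We show that, up to any prescribed exponential order, they are sums of quasinormal modes and of the terms which these modes generate in nonlinear perturbation theory. The proof alternates global resonance expansions for the linearized equations with changes of coordinates. Its main input is a polynomial resolvent bound, away from clusters of resonances of bounded size, in strips of arbitrary width. This bound holds for all stationary axisymmetric tensorial wave operators in the full subextremal range.
\end{abstract}

\maketitle

\section{Introduction}

A perturbed black hole is expected to return to equilibrium by ringing. Its metric should be a superposition of damped oscillations, the quasinormal modes, and of the combination tones which the nonlinearity produces from them. We prove this, without symmetry assumptions, for the equation
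\begin{equation}\label{EqEinstein}
  \Ric(g)=\Lambda g,\qquad\Lambda>0.
\end{equation}

Let $g_0$ be a subextremal Kerr--de Sitter metric with event horizon $r=r_e$ and cosmological horizon $r=r_c$. We work on
\[
  \Omega=\Omega_\delta=[0,\infty)_t\times X,\qquad X=[r_e-\delta,r_c+\delta]_r\times\Sph^2_{\theta,\varphi},
\]
where $\delta>0$ is small and the coordinates are regular at both future horizons; see \S\ref{SubsecMetric}. We write $u=\cO(e^{-\alpha t})$ if $e^{\alpha t}u$ and all its derivatives are bounded.

A tensor $u$ has \emph{azimuthal number} $m\in\Z$ if $\cL_{\pa_\varphi}u=imu$. If moreover $u=e^{st}u_0$ with $u_0$ smooth and independent of $t$, we call $u$ a \emph{mode} of frequency $(s,m)$. If $u_0$ is a polynomial in $t$, we call $u$ a \emph{generalized mode}. Let $\cE$ be the linearization of $E(g)=2(\Ric(g)-\Lambda g)$ at $g_0$. A frequency is \emph{quasinormal} if there is a mode $h$ of this frequency with $\cE h=0$ which is not of the form $\cL_Yg_0$ for a mode $Y$.

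Hintz and Vasy \cite{HV18} proved that smooth initial data close to those of a Schwarzschild--de Sitter black hole evolve into a solution $g=g_0+\cO(e^{-\alpha t})$ of \eqref{EqEinstein}. Here $g_0$ is a slowly rotating Kerr--de Sitter metric and $\alpha>0$ is small. For these solutions, our result reads as follows.

\begin{thm}\label{ThmBaby}
Let $g$ be such a solution, and let $N>0$. After a change of coordinates which tends to the identity exponentially fast,
\[
  g=g_0+\sum_jh_j+\frac1{2!}\sum_{j_1,j_2}h_{j_1j_2}+\dots+\frac1{n!}\sum_{j_1,\dots,j_n}h_{j_1\dots j_n}+\cO(e^{-Nt})
\]
for some $n$. Each $h_j$ solves $\cE h_j=0$ and is a finite sum of generalized modes with quasinormal frequencies. The term $h_{j_1\dots j_k}$ is a finite sum of generalized modes which is generated by $h_{j_1},\dots,h_{j_k}$ in $k$-th order perturbation theory. All series converge absolutely, together with all derivatives.
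\end{thm}

This is a special case of Theorem~\ref{ThmFull} below, which allows any subextremal $g_0$. Finding ringdown asymptotics for nonlinear solutions was stated as an open problem in \cite[\S1.1.2]{H18}, for the Einstein--Maxwell system; we treat the vacuum case.

Our starting point is the method of Hintz \cite{H16} for quasilinear waves on de Sitter space. One views the nonlinear equation as a linear equation on all of $\Omega$. Its stationary part, the normal operator, determines the asymptotics through a contour shift, and the other terms decay faster and are treated by iteration. On de Sitter space, every strip $|\Re s|\leq\beta$ contains finitely many resonances. On a black hole, the trapped null geodesics create infinitely many once $\beta$ is large. We therefore need resolvent bounds \emph{inside} the bands of resonances. We also need to sum the interactions of infinitely many modes, and to remove the resonances which only reflect the choice of gauge.

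Since resonances may lie very close to each other, we keep nearby ones together. Put $T=\cL_{\pa_t}$. A \emph{packet} with center $(s_0,m)$, radius $\eps$ and order at most $d$ is a smooth tensor $w$ with azimuthal number $m$ such that $p(T)w=0$, where $p$ is a monic polynomial of degree at most $d$ whose roots lie within $\eps$ of $s_0$. Thus $w$ is a finite sum of generalized modes. We measure its size by
\begin{equation}\label{EqPacketNorm}
  [w]_l=(1+|s_0|+|m|)^l\sup_\Omega e^{-(\Re s_0+\eps)t}\sum_{|\kappa|\leq l}|\pa^\kappa w|.
\end{equation}

Let $E_i$ be the $i$-th derivative of $E$ at $g_0$, a symmetric $i$-linear differential operator. For a tuple $J=(j_1,\dots,j_k)$ and a set $A\subset\{1,\dots,k\}$, put $J_A=(j_i)_{i\in A}$. The equations of perturbation theory are
\begin{equation}\label{EqHierarchy}
  \cE h_J=F_J:=-\sum_{i\geq2}\ \sum_{\{A_1,\dots,A_i\}}E_i(h_{J_{A_1}},\dots,h_{J_{A_i}}),
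\end{equation}
where the inner sum runs over the partitions of $\{1,\dots,k\}$ into $i$ nonempty sets. In the following, $\delta_0>0$ is a constant which only depends on $g_0$.

\begin{thm}\label{ThmFull}
Let $g_0$ be any subextremal Kerr--de Sitter metric. Suppose that $g=g_0+\cO(e^{-\alpha t})$, $\alpha>0$, solves \eqref{EqEinstein} on $\Omega_{\delta_1}$. Let $0<\delta<\min(\delta_0,\delta_1)$, $N>0$ and $0<\eps\leq\min(1,\alpha/12)$. Then there exist integers $n,d$, a diffeomorphism $\phi=\mathrm{id}+\cO(e^{-\alpha t/2})$ of $\Omega_{\delta_1}$, a countable set $\cJ$, and packets $h_J$ of order at most $d$, symmetric in $J$, such that
\begin{equation}\label{EqExpansion}
  \phi^*g=g_0+\sum_{k=1}^n\frac1{k!}\sum_{J\in\cJ^k}h_J+\cO(e^{-Nt})\quad\text{on }\Omega_\delta.
\end{equation}
The packets have the following properties.
\begin{enumerate}
\item For $j\in\cJ$, the packet $h_j$ has radius $\eps$ and center $(s_j,m_j)$, with $\Re s_j\leq-\alpha+\eps$. It solves $\cE h_j=0$, and its frequencies are quasinormal. Moreover, $\sum_j[h_j]_l<\infty$ for all $l$.
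\item For $J\in\cJ^k$, $k\geq2$, the packet $h_J$ has radius $(2k-1)\eps$ and center $\sum_i(s_{j_i},m_{j_i})$. It solves \eqref{EqHierarchy} and is constructed from $h_{j_1},\dots,h_{j_k}$ alone. Each of its frequencies is a frequency of $F_J$ or is quasinormal. For every $l$ there are $l'$ and $C$, independent of $J$, such that
\begin{equation}\label{EqProduct}
  [h_J]_l\leq C\prod_{i=1}^k[h_{j_i}]_{l'}.
\end{equation}
\end{enumerate}
\end{thm}

In particular, every frequency in \eqref{EqExpansion} is a finite sum of quasinormal frequencies. We do not assume mode stability. We also do not claim that the series still converge when the packets are split into individual modes. The linear theory behind Theorem~\ref{ThmFull} gives a second result.

\begin{thm}\label{ThmLinear}
Let $g_0$ be subextremal and $0<\delta\leq\delta_0$. Let $P$ be a stationary axisymmetric differential operator on a tensor bundle which differs from $-\Box_{g_0}$ by terms of order at most one. Let $\beta>0$ and $0<\eps\leq1$. If $u$ is smooth on $\Omega_\delta$ and $Pu=\cO(e^{-\beta t})$, then
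\[
  u=\sum_ju_j+\cO(e^{-(\beta-\eps)t}).
\]
Here the $u_j$ are packets of radius $\eps$ and bounded order, $Pu_j=0$, and $\sum_j[u_j]_l<\infty$ for all $l$.
\end{thm}

Expansions to arbitrary order were previously obtained for linear scalar waves. Bony and H\"afner \cite{BH} treated Schwarzschild--de Sitter space, using the description of the resonances by S\'a Barreto and Zworski \cite{SZ}, and Dyatlov \cite{D12} treated slowly rotating Kerr--de Sitter spaces. In these settings their results are more precise than Theorem~\ref{ThmLinear}, since they locate the individual resonances. Dyatlov \cite{D15} also described the first band of resonances under a pinching condition on the trapped flow. The framework of Vasy \cite{V13}, combined with the trapping estimates of \cite{WZ,D16}, gives expansions which stop before the first band. These were extended to tensors by Hintz \cite{H17}, and to the full subextremal range by Petersen and Vasy \cite{PV}.

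For nonlinear equations, exponential convergence was proved in \cite{HV16,HV18,H18} and by Fang \cite{Fang}. Assuming mode stability, Hintz, Petersen and Vasy \cite{HPV} proved it in the full subextremal range; Theorem~\ref{ThmFull} applies to their solutions as well. In the physics literature, higher order perturbation theory has been developed formally, see e.g.\ \cite{CL}, and quadratic modes have been identified in simulations of black hole mergers \cite{Cheung,Mitman}.

\subsection{Preliminaries and outline of the paper}

We call an operator $P$ as in Theorem~\ref{ThmLinear} a \emph{wave operator}. We regard $X$ as a shell in $\R^3$ and use Cartesian components of tensors. The \emph{normal operator family} $\wh P_m(s)=e^{-st}Pe^{st}$ acts on $t$-independent tensors with azimuthal number $m$. The poles of its inverse are the \emph{resonances} of $P$.

In \S\ref{SecGeometry}, we attach a radial phase function to each real frequency. If the frequency is that of a trapped null geodesic, the phase parametrizes the geodesics which flow away from the trapped set. In \S\ref{SecRegularity}, we factor out this phase and commute $k$ times with a radial vector field. This produces a damping term of size $k$, which dominates all first order terms, including those coming from $\Re s$ and from the tensor bundle. The commutator is a variant of those of Holzegel and Kauffman \cite{HK} and Mavrogiannis \cite{Mav}, and is closely related to the operators used in \cite{D16}. Commuting many times to reach deeper strips follows Warnick's treatment of the red-shift \cite{W}.

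The resulting estimate holds on a subspace whose codimension is bounded \emph{uniformly in the frequency}. In \S\ref{SecResolvent}, we deduce resolvent bounds from this by a determinant argument, in the spirit of \cite{TZ,SjZ}, and prove Theorem~\ref{ThmLinear}. We turn to the Einstein equations in \S\ref{SecEinstein}.

\section{The geometry of Kerr--de Sitter space}\label{SecGeometry}

\subsection{The metric}\label{SubsecMetric}

For $M>0$ and $a\in\R$, put
\begin{gather*}
  \mu=(r^2+a^2)(1-\tfrac\Lambda3r^2)-2Mr,\qquad\rho^2=r^2+a^2\cos^2\theta,\\
  \Xi=1+\tfrac\Lambda3a^2,\qquad\varkappa=1+\tfrac\Lambda3a^2\cos^2\theta.
\end{gather*}
Subextremality means that $\mu$ has four distinct real roots. The two largest are $0<r_e<r_c$. Let $f(r)$ be the product of $(1-\mu/(r^2+a^2))^{1/2}$ with a smooth function with values in $[-1,1]$ which is $-1$ near $r_e$ and $1$ near $r_c$. We choose it so that $f\mu'\leq0$. With $\mathsf K=\Xi((r^2+a^2)\pa_t+a\pa_\varphi)$, the metric is given by
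\begin{equation}\label{EqMetric}
  \rho^2g_0^{-1}=\frac{(\mu\pa_r-f\mathsf K)^2-\mathsf K^2}{\mu}+\varkappa\pa_\theta^2+\frac{\Xi^2}{\varkappa\sin^2\theta}(a\sin^2\theta\,\pa_t+\pa_\varphi)^2.
\end{equation}
Boyer--Lindquist coordinates would correspond to $f=0$. Our choice makes \eqref{EqMetric} smooth across $r_e$ and $r_c$. Since $(1-f^2)/\mu\geq(r^2+a^2)^{-1}$, the differential $dt$ is timelike. The two lateral boundaries of $\Omega$ are spacelike, and future causal curves leave $\Omega$ through them.

\subsection{Radial phase functions}

For $(\omega,m)\in\R^2\setminus\{0\}$, put $K(r)=\Xi((r^2+a^2)\omega+am)$, and let $V=K^2/\mu$ on $(r_e,r_c)$. For a number $e>0$, we have $e\mu-K^2=R(r^2)-2Mer$, where
\begin{equation}\label{EqR}
  R(\xi)=e(\xi+a^2)(1-\tfrac\Lambda3\xi)-\Xi^2((\xi+a^2)\omega+am)^2
\end{equation}
is a strictly concave quadratic polynomial. The description of the critical points of $V$ is due to Petersen and Vasy \cite{PV}; we include a short proof.

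\begin{lemma}\label{LemmaCritical}
If $V'(r_0)=0$ and $e=V(r_0)>0$, then $V''(r_0)>0$ and $R'(r_0^2)=Me/r_0$. There is exactly one such $r_0$ if $K$ has no zero in $[r_e,r_c]$, and there is none otherwise.
\end{lemma}
\begin{proof}
The function $\psi=e\mu-K^2$ satisfies $\psi(r_0)=\psi'(r_0)=0$. Since $\psi'=2rR'(r^2)-2Me$, this gives the value of $R'(r_0^2)$. Moreover, $\psi'$ is strictly concave for $r>0$. If $\psi''(r_0)\geq0$, then $\psi'<0$ on $(0,r_0)$, so $\psi(r_e)>0$. This contradicts $\psi(r_e)=-K(r_e)^2$. Hence $V''(r_0)>0$.

It follows that $V$ has no positive local maximum. If $K$ has no zero, then $V\to\infty$ at both endpoints, and $V$ has exactly one critical point. If $K$ has a zero in $[r_e,r_c]$, then $V$ tends to $0$ there, and a point $r_0$ as above would force a positive local maximum in between.
\end{proof}

From now on, $K$ and $V$ refer to a unit vector $\nu\in\Sph^1$ in place of $(\omega,m)$. Fix $\nu_0\in\Sph^1$. For $\nu$ near $\nu_0$, we choose a real function $y(r)$ near $[r_e,r_c]$, depending continuously on $\nu$ in the $C^\infty$ topology, such that
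\begin{equation}\label{EqY}
  y(r_e)=K(r_e),\qquad y(r_c)=-K(r_c).
\end{equation}
Then $q=(K^2-y^2)/\mu$ is smooth. There are two cases.

\emph{Case I: $K$ has no zero in $[r_e,r_c]$ for $\nu=\nu_0$.} For all $\nu$ near $\nu_0$, let $q=V(r_0)>0$. The function $K^2-q\mu$ is positive except for a nondegenerate double zero at $r_0$. We let $y$ be its smooth square root with $y(r_e)=K(r_e)$. It changes sign at $r_0$, so \eqref{EqY} holds.

\emph{Case II: $K$ has a zero in $[r_e,r_c]$ for $\nu=\nu_0$.} At $\nu_0$, we take $y=-K$ if $K(r_e)=0$, and $y=K$ if $K(r_c)=0$. Otherwise $K(r_e)K(r_c)<0$, and we take $y=\operatorname{sgn}K(r_e)\,(K^2+\mu)^{1/2}$. Thus $q\equiv0$ or $q\equiv-1$ at $\nu_0$. For nearby $\nu$, we add to this $y$ the affine function of $r$ which restores \eqref{EqY}.

Put $n=y\mu'-2\mu y'$. For $\nu=\nu_0$ and $r\in[r_e,r_c]$, we claim that
\begin{equation}\label{EqZeros}
  n(r)=0\quad\Longrightarrow\quad K(r)=0.
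\end{equation}
At the endpoints this follows from \eqref{EqY}. In the interior, $yn=-\mu^2V'$ because $q$ is constant. So the claim follows from Lemma~\ref{LemmaCritical}; in Case~I we also use that $y$ and $V'$ both have a simple zero at $r_0$.

Let $e_0=0$ in Case~I, and let $e_0$ be a positive number in Case~II; it is fixed in \eqref{EqThetaLower} below. For small $\eta>0$, let $I_\eta$ be the component of $\{\mu\geq-\eta/2\}$ which contains $[r_e,r_c]$. For $(\zeta,\tau)\in\R^2$, define
\[
  \mathsf p=\mu\zeta^2+2y\zeta\tau+(e_0-q)\tau^2,\qquad\ell=(n-2\eta y')\tau-\eta\mu'\zeta.
\]

\begin{lemma}\label{LemmaPositive}
There exist $\eta,A,c>0$ such that $\mathsf p+A\ell^2\geq c(\zeta^2+\tau^2)$ for all $r\in I_\eta$ and all $\nu$ near $\nu_0$.
\end{lemma}
\begin{proof}
By compactness and continuity, it suffices to show for $\nu=\nu_0$ and small $\eta$ that $\mathsf p>0$ whenever $\ell=0$ and $(\zeta,\tau)\neq0$. If $\tau=0$, then $\mu'=0$, so $\mu>0$ and $\mathsf p>0$. Suppose the claim fails with $\tau=1$ along a sequence with $\eta\to0$ and $r\to\bar r\in[r_e,r_c]$.

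If $\zeta$ stays bounded along a subsequence, then $n(\bar r)=0$. By \eqref{EqZeros}, we have $K(\bar r)=0$, so we are in Case~II. If $\mu(\bar r)>0$, then $\mathsf p=((\mu\zeta+y)^2-K^2)/\mu+e_0$ is at least $e_0$ in the limit. If $\mu(\bar r)=0$, then $y(\bar r)=0$ and $q=0$, so $\mathsf p\to e_0$. Both contradict $\mathsf p\leq0$.

If $|\zeta|\to\infty$, then $\mathsf p\leq0$ forces $\mu(\bar r)=0$, hence $\mu'(\bar r)\neq0$. The equation $\ell=0$ gives $y=\eta\zeta+O(\mu+\eta)$, and therefore
\[
  \mathsf p=(1+o(1))(\mu+2\eta)\zeta^2+e_0-q.
\]
In Case~II this is positive. In Case~I we have $\eta\zeta\to y(\bar r)\neq0$, so $\mathsf p\to\infty$. This is again a contradiction.
\end{proof}

\subsection{The angular operator}

Let $\omega\in\Z+\frac12$ and $m\in\Z$, and write $(\omega,m)=\lambda\nu$ with $|\nu|=1$, so that $\lambda\geq\frac12$. The operator
\[
  \Theta=-\frac1{\sin\theta}\pa_\theta\,\varkappa\sin\theta\,\pa_\theta+\frac{\Xi^2}{\varkappa\sin^2\theta}(a\omega\sin^2\theta-i\pa_\varphi)^2
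\]
is smooth, elliptic, self-adjoint and nonnegative on $\Sph^2$. We let it act componentwise on tensors with azimuthal number $m$. In a suitable constant basis, the components of such a tensor are functions with azimuthal numbers $m'=m+O(1)$.

In Case~II, the vanishing of $K$ gives $|a\omega|<|m|$ in the direction $\nu_0$. Hence there is $e_0>0$ such that
\begin{equation}\label{EqThetaLower}
  \Theta\geq e_0\lambda^2
\end{equation}
for $\nu$ near $\nu_0$ and large $\lambda$. In this case we add a fixed constant to $\Theta$, so that \eqref{EqThetaLower} holds for all $\lambda$. In Case~I, \eqref{EqThetaLower} is trivial, and we need the following bound instead.

\begin{lemma}\label{LemmaGap}
In Case~I, for every $B>0$, the number of eigenvalues of $\Theta$ in $[\lambda^2q-B\lambda,\lambda^2q+B\lambda]$ is bounded independently of $(\omega,m)$.
\end{lemma}
\begin{proof}
We may take $\lambda$ large and consider functions with a single azimuthal number $m'$. Introduce $x\in\R$ by $\pa_x=\varkappa\sin\theta\,\pa_\theta$, with $x=0$ at the equator, and put $\sigma=\sin^2\theta$. A real eigenfunction $\psi(x)$ with eigenvalue $e$ satisfies
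\[
  \psi''+Q\psi=0,\qquad Q=e\varkappa\sigma-\Xi^2(a\omega\sigma+m')^2.
\]
If $m'=m$, then $dQ/d\sigma=R'(-a^2\cos^2\theta)$, with $R$ as in \eqref{EqR}. For $e=\lambda^2q$, this is at least $Me/r_0$ by Lemma~\ref{LemmaCritical} and concavity. Changing $e$ by $O(\lambda)$ and $m'$ by $O(1)$ changes it by $O(\lambda)$. Thus $dQ/d\sigma$ is comparable to $\lambda^2$, and
\[
  Q'(x)\geq c\lambda^2\sigma\min(|x|,1)\quad(x<0),\qquad|Q(x)-Q(0)|\leq C\lambda^2x^2.
\]
Moreover $Q(0)=\max Q>0$, since an eigenfunction exists.

Put $\gamma^2=Q(0)+\lambda$ and $\mathcal H=\gamma^2\psi(0)^2+\psi'(0)^2$. We claim that
\begin{equation}\label{EqMass}
  \int_{-\infty}^0\sigma\psi^2\,dx\leq\frac{C\mathcal H}{\lambda\gamma}.
\end{equation}
The function $Q\psi^2+\psi'^2$ has derivative $Q'\psi^2$ and vanishes at $-\infty$. Hence it increases on $(-\infty,0)$, and $\int_{-\infty}^0Q'\psi^2\leq\mathcal H$. Let $x_1=c_1\gamma/\lambda$, with $c_1$ so small that $x_1\leq1$ and $|Q-Q(0)|\leq\gamma^2/4$ on $[-x_1,0]$. The lower bound on $Q'$ gives \eqref{EqMass} for the integral over $x<-x_1$. On $[-x_1,0]$ we have $\psi^2\leq C\mathcal H/\gamma^2$. Indeed, if $Q(0)\geq\lambda$, this follows from $Q\geq\gamma^2/4$ and the monotonicity just noted. If $Q(0)<\lambda$, then $\gamma x_1\leq2c_1$, and it follows from Gr\"onwall's inequality. This proves \eqref{EqMass}.

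By Sturm--Liouville theory, the eigenvalues are simple and the eigenfunctions alternate in parity. Let $\psi_1$ be even and $\psi_2$ be odd, with neighboring eigenvalues $e_1,e_2$ such that $|e_1-e_2|\leq\lambda$. Their values of $\gamma$ are then comparable. The Wronskian identity and \eqref{EqMass} give
\[
  0\neq|\psi_1(0)\psi_2'(0)|=|e_1-e_2|\,\Bigl|\int_{-\infty}^0\varkappa\sigma\psi_1\psi_2\,dx\Bigr|\leq C\lambda^{-1}|e_1-e_2|\,|\psi_1(0)\psi_2'(0)|.
\]
So the eigenvalues in question are at least $\lambda/C$ apart.
\end{proof}

\section{Regularity along the outgoing flow}\label{SecRegularity}

Let $P$ be a wave operator, and let $(\omega,m)=\lambda\nu$ be as above, with $\nu$ near $\nu_0$. By \eqref{EqY}, there is a smooth real function $S(r)$ with $S'=(fK+y)/\mu$. Using \eqref{EqMetric}, we find
\begin{equation}\label{EqConj}
\begin{gathered}
  P(z):=e^{-i\lambda S}\rho^2\wh P_m(i\omega+z)e^{i\lambda S}=P_0+P_1(z),\\
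  P_0=-\mu\pa_r^2-2i\lambda y\pa_r+\Theta-\lambda^2q.
\end{gathered}
\end{equation}
Here $P_1(z)$ is polynomial in $z$. It is the sum of a first order operator and of $\lambda$ times an operator of order zero. For bounded $z$, the coefficients of both are bounded in $C^\infty$, uniformly in $(\omega,m)$.

With $\eta$ from Lemma~\ref{LemmaPositive}, put $w=(\mu+\eta)^{1/2}$ and $D=w\pa_r$. We write $\|\cdot\|$ for the norm of $L^2(X,dr\,d\mathrm{vol}_{\Sph^2})$, and define
\[
  \|u\|_\lambda^2=\|\nabla u\|^2+\lambda^2\|u\|^2,\quad
  \|u\|_{X_k}^2=\sum_{j\leq k}\|D^ju\|_\lambda^2,\quad
  \|u\|_{Y_k}^2=\sum_{j\leq k}\|D^ju\|^2.
\]
The proof below assigns to each $\nu_0$ a neighborhood which only depends on $g_0$. We cover $\Sph^1$ by finitely many of these neighborhoods and assign each $\nu$ to one of them. We then fix $\delta_0>0$ so that $[r_e-\delta_0,r_c+\delta_0]$ lies in all the corresponding intervals $I_\eta$, and we assume $0<\delta\leq\delta_0$.

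\begin{prop}\label{PropMain}
Let $\cU\subset\C$ be bounded. For every sufficiently large $k$ there is $C$ such that the following holds for all $(\omega,m)$, all $z\in\cU$, and all smooth $u$ with azimuthal number $m$.
\begin{enumerate}
\item We have $\|u\|_{X_k}\leq C(\|P(z)u\|_{Y_k}+\|u\|_\lambda)$.
\item We have $\|u\|_{X_k}\leq C\|P(z)u\|_{Y_k}$ if $u$ lies in the common kernel of certain continuous linear functionals on $L^2$, whose number is at most $C$.
\item For the same $k$, statement (2) also holds for $z\in\cU+[0,\infty)$, with a constant which depends on $(\omega,m,z)$.
\end{enumerate}
\end{prop}
\begin{proof}
In Steps 1 and 2, the constants $c,C$ do not depend on $k,\delta,P,\cU$, whereas $C_k$ may depend on all of these. No constant depends on $(\omega,m)$ until Step~4. Since $P_0=-(\mu/w^2)D^2-2i\lambda(y/w)D+\Theta-\lambda^2q$ up to a bounded multiple of $D$, commuting with $D$ produces the operator
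\begin{align*}
  H&=-D(\mu/w^2)\,D-2i\lambda D(y/w)\\
   &=w^{-2}\bigl(-\eta\mu'\pa_r+i\lambda(n-2\eta y')\bigr)=:n_1\pa_r+i\lambda n_0.
\end{align*}
Note that $w^2Hv=i\ell(-i\pa_rv,\lambda v)$.

\textbf{Step 1. The damped operator.} We show that for large $k$,
\begin{equation}\label{EqDamped}
  k\|v\|_\lambda\leq C\|G\|+C_k\|v\|,\qquad G=(P_0+kH)v.
\end{equation}
Write $v'=\pa_rv$, and let $|\cdot|_\pa$ be the $L^2$ norm on $\pa X$. Integrating by parts in $r$, we obtain
\begin{multline*}
  2\Re\la P_0v,Hv\ra=O(\|v\|_\lambda^2)\\
  +\Bigl[n_1\Bigl(-\mu\|v'-i\lambda\zeta_0v\|_{L^2(\Sph^2)}^2+\bigl\la(\lambda^2\mathsf p(\zeta_0,1)+\Theta-e_0\lambda^2)v,v\bigr\ra_{L^2(\Sph^2)}\Bigr)\Bigr]_{r_e-\delta}^{r_c+\delta},
\end{multline*}
where $\zeta_0=-n_0/n_1$. At both endpoints $\mu<0$, and $\mathsf p(\zeta_0,1)>0$ by Lemma~\ref{LemmaPositive}. Further, $n_1<0$ at the left endpoint and $n_1>0$ at the right one. In view of \eqref{EqThetaLower}, the boundary term is therefore at least $2c_\delta|v'|_\pa^2$ for some $c_\delta>0$. Hence
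\begin{equation}\label{EqMult}
  k\|Hv\|^2+c_\delta|v'|_\pa^2\leq C\|G\|\|v\|_\lambda+C\|v\|_\lambda^2.
\end{equation}

Next, we integrate by parts in $\Re\la P_0v,v\ra$ and apply Lemma~\ref{LemmaPositive} to $(\zeta,\tau)=(-iv',\lambda v)$. The nonnegative term $\la(\Theta-e_0\lambda^2)v,v\ra$ controls the angular derivatives of $v$ modulo $\lambda^2\|v\|^2$. We get
\[
  c\|v\|_\lambda^2\leq\|Hv\|^2+C|\la P_0v,v\ra|+C_k\|v\|_\lambda\|v\|+C|v'|_\pa|v|_\pa.
\]
We multiply this by $k$, insert $P_0v=G-kHv$, and use \eqref{EqMult} together with the trace inequality $|v|_\pa^2\leq C\|v\|_\lambda\|v\|$. The result is
\[
  (ck-C)\|v\|_\lambda^2\leq C\|G\|\|v\|_\lambda+C_k(\|G\|+\|v\|_\lambda)\|v\|,
\]
which implies \eqref{EqDamped}.

\textbf{Step 2. Commuting $k$ times.} Let $v=D^ku$. By the Leibniz rule,
\begin{equation}\label{EqLeibniz}
  \|(P_0+kH)v\|\leq\|P(z)u\|_{Y_k}+C_P\|v\|_\lambda+C_k\|u\|_{X_{k-1}}+\lambda^2\|[D^k,q]u\|.
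\end{equation}
Here $C_P$ depends on $P$ and $\cU$, but not on $k$. In Case~I, the last term vanishes.

In Case~II, we have $\Theta-\lambda^2q(r)\geq c\lambda^2$ for $\nu$ near $\nu_0$. We apply $D^j$ to \eqref{EqConj} and solve for $(\Theta-\lambda^2q)D^ju$. By induction on $j<k$, this gives
\[
  \lambda^2\|D^ju\|\leq C\|D^{j+1}u\|_\lambda+C_k(\|u\|_{X_j}+\|P(z)u\|_{Y_j}).
\]
So the last term of \eqref{EqLeibniz} is at most
\[
  Ck\sup|Dq|\,\|v\|_\lambda+C_k(\|u\|_{X_{k-1}}+\|P(z)u\|_{Y_k}).
\]
Now $Dq=0$ at $\nu_0$. We shrink the neighborhood of $\nu_0$, independently of $k,\delta,P,\cU$, until the first summand can be absorbed by half of the left hand side of \eqref{EqDamped}.

In both cases, we take $k$ large compared to $C_P$ and conclude that
\begin{equation}\label{EqTop}
  \|u\|_{X_k}\leq C_k(\|P(z)u\|_{Y_k}+\|u\|_{X_{k-1}}).
\end{equation}
By interpolation in $r$, we may replace $\|u\|_{X_{k-1}}$ here by $\|u\|_*=\|(\lambda^2+\Theta)^{1/2}u\|$. This proves (1).

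\textbf{Step 3. Reduction to bounded codimension.} Constants may now depend on $k$. Put $e_*=\lambda^2q$ in Case~I and $e_*=0$ in Case~II. Equation~\eqref{EqConj}, combined with \eqref{EqThetaLower} in Case~II, gives
\[
  \|(\Theta-e_*)u\|\leq C(\|P(z)u\|+\|u\|_{X_1}).
\]
For $B\geq1$, let $\Pi$ be the spectral projection of $\Theta$ onto $[e_*-B\lambda,e_*+B\lambda]$. Its rank is bounded in terms of $B$, by Lemma~\ref{LemmaGap} in Case~I and by \eqref{EqThetaLower} in Case~II. Since $\lambda^2+\Theta\leq C\lambda^2+|\Theta-e_*|$, we have
\[
  \|(I-\Pi)u\|_*\leq CB^{-1/2}\|(\Theta-e_*)u\|,\qquad\|\Pi u\|_*\leq C_B\lambda\|\Pi u\|.
\]
Suppose that the first $B'$ coefficients of the cosine series of $\Pi u$ in $r$ vanish. This is a bounded number of linear conditions, and it implies $\lambda\|\Pi u\|\leq C\|u\|_{X_1}/B'$. Choosing first $B$ and then $B'$ large, we can absorb the term $\|u\|_*$ in the estimate of Step~2. This proves (2).

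\textbf{Step 4. Increasing the real part of $z$.} Fix $(\omega,m)$, $z\in\cU$ and $x\geq0$. Up to terms of order zero, $P(z+x)-P(z)$ equals $b\pa_r$ with $b=2x\Xi f(r^2+a^2)$. Since $f\mu'\leq0$, we have $bn_1\geq0$. So if we add $b\pa_r$ to $P_0$ in Step~1, its contribution to \eqref{EqMult} has the favorable sign, up to a multiple of $\|v\|_\lambda\|v\|$. Thus \eqref{EqDamped} and \eqref{EqTop} persist for the same $k$, with $C_k$ depending on $(\omega,m,x)$. Step~3 then gives (3).
\end{proof}

\section{Resolvent bounds and resonance expansions for linear waves}\label{SecResolvent}

\subsection{Resolvent bounds}

The following lemma turns Proposition~\ref{PropMain} into a bound on the number of poles.

\begin{lemma}\label{LemmaDet}
Let $\cU\subset\C$ be bounded, open and connected. Let $\cU'\subset\cU$ be compact and $z_0\in\cU$. Let $P(z)$, $z\in\cU$, be a holomorphic family of Fredholm operators of index zero between Hilbert spaces. Assume that $\|P'(z)\|\leq C$ and $\|P(z_0)^{-1}\|\leq C$, and that for each $z$ we have $\|u\|\leq C\|P(z)u\|$ on a subspace of codimension at most $C$. Then there is a monic polynomial $p$ of degree at most $d$, whose roots are poles of $P(z)^{-1}$, such that $\|p(z)P(z)^{-1}\|\leq C'$ on $\cU'$. Here $d$ and $C'$ only depend on $C,\cU,\cU',z_0$.
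\end{lemma}
\begin{proof}
Enlarge $\cU'$ so that it is connected and contains $z_0$, and let $z_1\in\cU'$. As the index is zero, $P(z_1)=U|P(z_1)|$ with $U$ unitary. The spectral projection $\Pi$ of $|P(z_1)|$ onto $[0,1/C)$ has rank at most $C$. Put $F=C^{-1}U\Pi$. Then $\|(P(z)+F)^{-1}\|\leq2C$ for $|z-z_1|<4\varrho$, where $\varrho>0$ is uniform. On this disc,
\[
  \Delta(z)=\det\bigl(I-F(P(z)+F)^{-1}\bigr)
\]
is holomorphic and uniformly bounded. By Cramer's rule, so is $\Delta(z)P(z)^{-1}$. Moreover, $1/\Delta(z)=\det(I+FP(z)^{-1})$.

Suppose that $P(z)^{-1}$ obeys a uniform bound at some point with $|z-z_1|<\varrho$. Then $|\Delta|$ is bounded below at that point. By Jensen's formula, $\Delta$ has a bounded number of zeros $\zeta_i$ in $|z-z_1|<3\varrho$. Harnack's inequality gives $|\Delta(z)|\geq c\prod|z-\zeta_i|$ for $|z-z_1|<2\varrho$. So $\prod(z-\zeta_i)P(z)^{-1}$ is uniformly bounded there. In particular, the supposition holds with $z_1$ replaced by any $z_2$ with $|z_2-z_1|<\varrho$. Starting at $z_0$, we cover $\cU'$ in a bounded number of such steps. We take for $p$ the product of the resulting polynomials.
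\end{proof}

\begin{thm}\label{ThmResolvent}
For a wave operator $P$, the inverse $\wh P_m(s)^{-1}$ is meromorphic in $s\in\C$ as an operator on smooth tensors. For every $\beta>0$ there is $d$ with the following property. For all $(\omega,m)$ there is a monic polynomial $p_{\omega,m}$ of degree at most $d$, whose roots are poles of $\wh P_m(s)^{-1}$, such that
\begin{equation}\label{EqResolvent}
  \|p_{\omega,m}(s)\wh P_m(s)^{-1}F\|_{H^l}\leq C_l\lambda^{C_l}\|F\|_{H^{l'}},\qquad|\Re s|\leq\beta,\quad|\Im s-\omega|\leq2.
\end{equation}
Here $l$ is arbitrary, and $l',C_l$ are independent of $(\omega,m)$.
\end{thm}
\begin{proof}
Since $dt$ is timelike and the lateral boundaries are outflow boundaries, the standard energy estimate gives $z_0>0$ such that
\begin{equation}\label{EqEnergy}
  \|u\|_{H^1}+|s|\|u\|\leq C\|\wh P_m(s)u\|,\qquad\Re s\geq z_0.
\end{equation}
As $|m|\|u\|\leq C\|u\|_{H^1}$, this implies $\|u\|_\lambda\leq C\|P(z)u\|$ for real $z\geq z_0$.

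Let $\cU$ be a disc containing $z_0$ and the rectangle $\cU'=\{|\Re z|\leq\beta,\ |\Im z|\leq2\}$, and let $k$ be large. Let $\cX$ and $\cY$ be the completions of the smooth tensors with azimuthal number $m$ in the norms $(\|u\|_{X_k}^2+\|P_0u\|_{Y_k}^2)^{1/2}$ and $\|u\|_{Y_k}$. By Proposition~\ref{PropMain}(3), the operator $P(z)\colon\cX\to\cY$ has closed range and finite-dimensional kernel for $z\in\cU+[0,\infty)$. It is injective for real $z\geq z_0$.

If $z$ is large depending on $k$, Laplace transforms of forward solutions of $P$ give a solution $u\in H^{k+2}\subset\cX$ of $P(z)u=F$ for every smooth $F$. So $P(z)$ is then invertible. By the constancy of the index, $P(z)$ is Fredholm of index zero for all $z\in\cU$. Parts (1) and (2) of Proposition~\ref{PropMain} now show that Lemma~\ref{LemmaDet} applies, uniformly in $(\omega,m)$. We put $p_{\omega,m}(s)=p(s-i\omega)$.

Let $F$ be smooth and $u=p(z)P(z)^{-1}F$. The inverses for different $k$ agree, so $u\in X_k$ for all $k$. Proposition~\ref{PropMain}(1) gives $\|u\|_{X_k}\leq C_k\|F\|_{Y_k}$, with the same polynomial $p$. Angular derivatives are recovered inductively from \eqref{EqConj} and the ellipticity of $\Theta$, at the cost of powers of $\lambda$. Undoing the conjugation also costs powers of $\lambda$. This proves \eqref{EqResolvent}. Finally, the inverses obtained for different $\omega$ and $\beta$ agree, because $\wh P_m(s)$ is injective on smooth tensors away from the poles.
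\end{proof}

\subsection{Clusters and contour shifting}\label{SubsecClusters}

Fix a strip $|\Re s|\leq\beta$, a number $0<\eps\leq1$, and finitely many wave operators. Let $\mathcal R_m$ be the set of all their resonances with azimuthal number $m$. We may also add a bounded number of further points to $\mathcal R_m$. By Theorem~\ref{ThmResolvent}, each unit disc meeting the strip contains at most $d'$ points of $\mathcal R_m$, with $d'$ independent of $m$.

Consider the union of the closed discs of radius $\eps/(8d')$ around the points of $\mathcal R_m$. We call its connected components \emph{clusters}. A cluster meeting the strip contains at most $d'$ points of $\mathcal R_m$, has diameter at most $\eps/4$, and has a boundary of bounded length. Outside the interiors of the clusters, \eqref{EqResolvent} bounds the resolvents polynomially in $|s|+|m|$.

For $\beta'\in\R$, let $\Gamma_m(\beta')$ be the boundary of the union of the half plane $\Re s\geq-\beta'+\eps/2$ and all clusters which meet it. We orient it upward. It lies in $\eps/4\leq\Re s+\beta'\leq3\eps/4$.

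\begin{proof}[Proof of Theorem~\ref{ThmLinear}]
Let $\chi(t)$ vanish for $t\leq0$ and equal $1$ for $t\geq1$, and put $F=P(\chi u)$. Let $\wh F_m(s)$ be the part of $\int e^{-st}F\,dt$ with azimuthal number $m$. It is holomorphic in $\Re s>-\beta$. In closed substrips, it decays rapidly in $|s|+|m|$ in every Sobolev norm.

By energy estimates, the $H^2$ norm of $u$ grows at most exponentially. By \eqref{EqEnergy}, the Laplace transform of $\chi u$ therefore equals $\sum_m\wh P_m(s)^{-1}\wh F_m(s)$ for large $\Re s$. We invert it and move the contour to $\Gamma_m(\beta)$, along crosscuts which avoid the interiors of the clusters. The integrals over $\Gamma_m(\beta)$ sum to $\cO(e^{-(\beta-\eps)t})$. Each cluster $\mathcal C$ which is crossed contributes
\begin{equation}\label{EqClusterIntegral}
  \frac1{2\pi i}\oint_{\pa\mathcal C}e^{st}\wh P_m(s)^{-1}\wh F_m(s)\,ds.
\end{equation}
This tensor is annihilated by $P$, and by $p_{\omega,m}(T)$ for a suitable $\omega$. It is thus a packet of bounded order and radius $\eps/2$, centered at any point of $\mathcal C$. Its norms \eqref{EqPacketNorm} decay rapidly as the center tends to infinity. For each $m$ there is a bounded number of clusters per unit height, so these norms are summable.
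\end{proof}

\section{The Einstein equations near Kerr--de Sitter space}\label{SecEinstein}

\subsection{Gauge fixing and pure gauge modes}

Put
\[
  \cG Y=\cL_Yg_0,\qquad\Ups h=-\bigl(\operatorname{div}(h-\tfrac12g_0\operatorname{tr}h)\bigr)^\sharp.
\]
Then $\Ups=\cG^*$ with respect to the pairings $2g_0(Y,Y')$ and $h\cdot h'-\frac12\operatorname{tr}h\operatorname{tr}h'$. Diffeomorphism invariance and the Bianchi identity give $\cE\cG=0$ and $\Ups\cE=0$. The operators
\[
  L=\cE+\cG\Ups,\qquad W=\Ups\cG
\]
are wave operators, and they satisfy $L\cG=\cG W$ and $\Ups L=W\Ups$. From now on, we denote the normal operator family of a stationary operator by the same letter as the operator.

The next lemma lets us estimate a gauge vector field by the perturbation which it generates. It rests on the classical fact that $\pa_t$ can be recovered from the curvature; see \cite{AAB} for related identities in linearized gravity.

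\begin{lemma}\label{LemmaLeft}
There is a smooth, stationary and axisymmetric differential operator $Z$ such that $Z\cG=T$. Consequently, $\Ups Z^*=-T$.
\end{lemma}
\begin{proof}
We use the following facts about $g_0$; see \cite{FKK}. The Weyl tensor, acting on self-dual complex 2-forms, has a simple eigenvalue $\Psi$ which is a nonzero constant multiple of $(r-ia\cos\theta)^{-3}$. If $\mathcal F$ is the eigenform with $\mathcal F\cdot\mathcal F=1$, then $\Psi^{-1/3}\mathcal F$ is a constant multiple of the self-dual part of the principal closed conformal Killing--Yano form. The divergence of this form is a nonzero constant multiple of $\pa_t$. Thus $\pa_t=c\,(\operatorname{div}(\Psi^{-1/3}\mathcal F))^\sharp$ for some $c\in\C$.

The eigenvalue is simple and nowhere zero. So the real part of the same expression defines a vector field $\mathcal T[g]$ for all metrics $g$ near $g_0$, with signs and roots fixed by continuity. It depends smoothly on the 3-jet of $g$, and $\mathcal T[\phi^*g]=\phi^*\mathcal T[g]$ for $\phi$ near the identity. Its linearization at $g_0$ therefore maps $\cG Y$ to $[Y,\pa_t]=-TY$. We let $Z$ be the negative of this linearization. The second identity follows by taking adjoints.
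\end{proof}

In the next two lemmas, we consider packets of bounded order and bounded radius $\varrho$, whose centers $(s_0,m)$ satisfy $-C\leq\Re s_0+\varrho+\eps\leq-1/C$. We write $[v]\lesssim[w]$ if for every $l$ there are $l',C_l$ with $[v]_l\leq C_l[w]_{l'}$, uniformly for such packets. We use the norms \eqref{EqPacketNorm} for vector fields as well.

\begin{lemma}\label{LemmaGauge}
Let $v$ be a packet of symmetric 2-tensors with radius $\varrho$. Then there is a vector field $Y$ such that $v-\cG Y$ is a packet with the same center and the same bound on the order, each of whose frequencies is quasinormal or a frequency of $\cE v$. In the norms for the radius $\varrho+\eps/2$ on the left, we have $[Y]\lesssim[v]$ and $[v-\cG Y]\lesssim[v]$.
\end{lemma}
\begin{proof}
Factor the minimal polynomial of $T$ on $v$ as $p_1p_2$. Here $p_1$ contains the roots which are quasinormal or frequencies of $\cE v$, and $p_2$ contains the others. Put $v_2=p_1(T)v$. Then $\cE v_2$ is annihilated by $p_2(T)$ and by the minimal polynomial of $T$ on $\cE v$. These polynomials are coprime, so $\cE v_2=0$.

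A generalized mode in $\ker\cE$ whose frequency is not quasinormal is the image of a generalized mode under $\cG$. Indeed, the coefficient of its highest power $t^j$ is a mode in $\ker\cE$, so it equals $\cG Y'$ for a mode $Y'$. We subtract $\cG(t^jY')$ and use induction on $j$. It follows that $v_2=\cG Y_0$ with $Y_0$ exponentially decaying. By Lemma~\ref{LemmaLeft},
\[
  Y_0(t)=-\int_t^\infty Zv_2(t')\,dt',
\]
so $[Y_0]\lesssim[v]$ for the radius $\varrho$.

Let $Y$ solve the ordinary differential equation $p_1(T)Y=Y_0$ with zero Cauchy data at $t=0$. Each root of $p_1$ costs at most a factor $1+t$, and the larger radius absorbs these factors. Finally, $p_1(T)(v-\cG Y)=0$, as required.
\end{proof}

\subsection{The linearized equations}

We first solve the linearized equations when the source is a packet.

\begin{lemma}\label{LemmaSolve}
Let $F$ be a packet of radius $\varrho$ with $\Ups F=0$. Then $\cE h=F$ has a solution $h$ which is a packet with the same center, radius $\varrho+\eps$, bounded order, and $[h]\lesssim[F]$. Each frequency of $h$ is quasinormal or a frequency of $F$.
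\end{lemma}
\begin{proof}
Let $p$ be the minimal polynomial of $T$ on $F$, and put $\wh F=\int_0^\infty e^{-st}F\,dt$. Integration by parts shows that $p(s)\wh F$ and $\Ups\wh F$ are polynomials in $s$. Their coefficients are given by derivatives of $F$ at $t=0$. By Lemma~\ref{LemmaLeft}, the function
\[
  \wh F_1=\wh F+s^{-1}Z^*\Ups\wh F
\]
satisfies $\Ups\wh F_1=0$. It has the same principal parts as $\wh F$ in $\Re s<0$. Since $\Ups L^{-1}\wh F_1=W^{-1}\Ups\wh F_1=0$, we have $\cE L^{-1}\wh F_1=\wh F_1$.

Form the clusters of the resonances of $L$ together with the roots of $p$. Let $\Gamma$ be the boundary of the union of those clusters which contain a root of $p$. Then
\[
  v=\frac1{2\pi i}\oint_\Gamma e^{st}L^{-1}\wh F_1\,ds
\]
solves $\cE v=F$. By Theorem~\ref{ThmResolvent}, it is a packet of bounded order and radius $\varrho+\eps/2$, with $[v]\lesssim[F]$. We apply Lemma~\ref{LemmaGauge} to it.
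\end{proof}

Next, we prove a version of Theorem~\ref{ThmLinear} in which only quasinormal frequencies appear.

\begin{prop}\label{PropLinEinstein}
Let $2\eps<\beta_1<\beta_2$. Suppose that $h=\cO(e^{-\beta_1t})$ and $\cE h=\cO(e^{-\beta_2t})$. Then
\[
  h=\cG Y+\sum_jh_j+\cO(e^{-(\beta_2-\eps)t}),\qquad Y=\cO(e^{-(\beta_1-2\eps)t}).
\]
The $h_j\in\ker\cE$ are packets of radius $\eps$ with quasinormal frequencies, and their order is bounded in terms of $\beta_2$. Their centers satisfy $-\beta_2\leq\Re s_j\leq-\beta_1+\eps$, and $\sum_j[h_j]_l<\infty$ for all $l$. If $h$ is real, we can take $Y$ real and the family $(h_j)$ invariant under complex conjugation.
\end{prop}
\begin{proof}
Let $\wh h_m$ and $\wh F_m$ be the azimuthal parts of the Laplace transforms of $\chi h$ and $F=\cE(\chi h)$. Then $\Ups\wh F_m=0$. Since $L(\wh h_m-\cG W^{-1}\Ups\wh h_m)=\cE\wh h_m$, we have the identity of meromorphic functions
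\[
  \wh h_m=\cG W^{-1}\Ups\wh h_m+L^{-1}\wh F_m,\qquad\Re s>-\beta_1.
\]
We form the clusters for $L$ and $W$, and invert the Laplace transform along $\Gamma_m(\beta_1)$. After summation over $m$, the first term gives $\cG Y'$ with $Y'=\cO(e^{-(\beta_1-\eps)t})$.

In the second term, we move the contour to $\Gamma_m(\beta_2)$ as in \S\ref{SubsecClusters}. This gives a remainder $\cO(e^{-(\beta_2-\eps)t})$ and a summable family of packets \eqref{EqClusterIntegral} of radius $\eps/2$. They lie in $\ker L$. They also lie in $\ker\Ups$, since $\Ups L^{-1}\wh F_m=W^{-1}\Ups\wh F_m=0$. Hence they lie in $\ker\cE$. We apply Lemma~\ref{LemmaGauge} to each of them and add the resulting vector fields to $Y'$. For real $h$, we finally average the expansion with its complex conjugate.
\end{proof}

\subsection{The nonlinear equations}

\begin{proof}[Proof of Theorem~\ref{ThmFull}]
Put $\gamma=\alpha-3\eps$, and fix $n$ with $(n+1)\gamma\geq N+\alpha$. We call a family $(h_j)_{j\in\cJ}$ \emph{admissible} if it satisfies part (1) of the theorem, is invariant under complex conjugation, has $\Re s_j\geq-N-\alpha$, and obeys the bound on the order which Proposition~\ref{PropLinEinstein} gives for $\beta_2\leq N+\alpha$.

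\textbf{Step 1. The approximate solution generated by an admissible family.} We construct $h_J$, $J\in\cJ^k$, by induction on $k\leq n$, making the same choice for all permutations of $J$. The source $F_J$ in \eqref{EqHierarchy} is a packet of bounded order. Its center is the sum of the centers of the $h_{j_i}$, and its radius is $(2k-2)\eps$, because each partition has at least two parts. It satisfies the bound \eqref{EqProduct}.

We claim that $\Ups F_J=0$. Introduce commuting formal variables $\tau_1,\dots,\tau_k$ with $\tau_i^2=0$, and put
\[
  g(\tau)=g_0+\sum_{\emptyset\neq A\subsetneq\{1,\dots,k\}}h_{J_A}\prod_{i\in A}\tau_i.
\]
By the inductive hypothesis, $E(g(\tau))=-\tau_1\cdots\tau_kF_J$. The contracted Bianchi identity for $g(\tau)$ now gives the claim.

Lemma~\ref{LemmaSolve} provides a packet $h_J$ with all the properties in part (2) of the theorem. If $\bar J$ is the tuple of the conjugate packets, we replace $h_J$ by $\frac12(h_J+\overline{h_{\bar J}})$. This preserves these properties, and it makes $h^{(k)}=\sum_{J\in\cJ^k}h_J$ real. By \eqref{EqProduct}, this sum converges absolutely with all derivatives, and $h^{(k)}=\cO(e^{-k\gamma t})$.

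Summing \eqref{EqHierarchy} over $J$ shows that the Taylor coefficients of $E(g_0+\sum_{k\leq n}\tau^kh^{(k)}/k!)$ in $\tau$ vanish up to order $n$. Hence, for large $t$,
\begin{equation}\label{EqApprox}
  g_\cJ:=g_0+\sum_{k=1}^n\frac{h^{(k)}}{k!}\quad\text{satisfies}\quad E(g_\cJ)=\cO(e^{-(N+\alpha)t}).
\end{equation}

\textbf{Step 2. Improving the remainder.} Let $\alpha\leq\beta<N$. Suppose that we have an admissible family $\cJ$ and a diffeomorphism $\phi=\mathrm{id}+\cO(e^{-\gamma t})$ of $\Omega_{\delta_1}$ such that
\begin{equation}\label{EqInduction}
  h:=\phi^*g-g_\cJ=\cO(e^{-\beta t})\quad\text{on }\Omega_\delta.
\end{equation}
For $\beta=\alpha$, this holds with $\cJ=\emptyset$ and $\phi=\mathrm{id}$. We show that $\beta$ can be increased by $\alpha/2$.

Both $\phi^*g$ and $g_\cJ$ equal $g_0+\cO(e^{-\gamma t})$. Subtracting \eqref{EqApprox} from $E(\phi^*g)=0$, we thus obtain $\cE h=\cO(e^{-(\beta+\gamma)t})$. Proposition~\ref{PropLinEinstein} gives
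\[
  h=\cG Y+\sum_{j\in\cJ'}h_j+\cO(e^{-(\beta+\alpha-4\eps)t}),\qquad Y=\cO(e^{-(\beta-2\eps)t}),
\]
where $Y$ is real and $\cJ'$ is an admissible family with $\Re s_j\leq-\beta+\eps$.

We apply Step~1 to $\cJ\sqcup\cJ'$, keeping the packets already constructed. Every new term $h_J$ with $k\geq2$ involves at least one packet from $\cJ'$ and at least one further packet. By \eqref{EqProduct},
\[
  g_{\cJ\sqcup\cJ'}=g_\cJ+\sum_{j\in\cJ'}h_j+\cO(e^{-(\beta+\alpha-6\eps)t}).
\]

Next, we extend $Y$ to $\Omega_{\delta_1}$ with the same decay. We cut it off near $t=0$ and near the lateral boundaries of $\Omega_{\delta_1}$, without changing it on $\Omega_\delta\cap\{t\geq1\}$. The time one flow $\psi$ of $-Y$ is then a diffeomorphism of $\Omega_{\delta_1}$. Since $\phi^*g-g_0=\cO(e^{-\gamma t})$ on $\Omega_{\delta_1}$, Taylor's formula gives
\[
  \psi^*\phi^*g=\phi^*g-\cG Y+\cO(e^{-(\beta+\alpha-5\eps)t}).
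\]
We combine the last three displays and use $6\eps\leq\alpha/2$. This proves \eqref{EqInduction} with $\phi\circ\psi$, $\cJ\sqcup\cJ'$ and $\beta+\alpha/2$ in place of $\phi$, $\cJ$ and $\beta$.

After finitely many repetitions of Step~2, we have $\beta\geq N$, and \eqref{EqInduction} is the expansion \eqref{EqExpansion}.
\end{proof}

The coordinates used in \cite{HV18} differ from ours by a smooth stationary change of variables. So the solutions constructed there satisfy the hypothesis of Theorem~\ref{ThmFull}, and Theorem~\ref{ThmBaby} follows.

\end{document}
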